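\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Jac}{\operatorname{Jac}}
\newcommand{\Imag}{\operatorname{Im}}
\newcommand{\cF}{\mathcal F}
\newcommand{\cW}{\mathcal W}
\newcommand{\cX}{\mathcal X}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cO}{\mathcal O}
\newcommand{\tX}{\widetilde X}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}

\begin{document}
\title[Lens space and small Seifert Dehn fillings]{Lens space and small
Seifert Dehn fillings are at distance at most two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that if one Dehn filling of a one-cusped hyperbolic $3$-manifold
is a lens space and another is a non-Haken Seifert fibred space, then the
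two slopes are at distance at most two. The bound is sharp. When it is
attained, both slopes adjacent to the given pair are exceptional. The proof
compares the Culler--Shalen count of complex characters with a signed count
of real characters.
\end{abstract}

\maketitle

\section*{Introduction}

Let $M$ be a compact orientable $3$-manifold with torus boundary whose
interior has a complete hyperbolic metric of finite volume. Suppose that the
filling $M(\mu)$ is a lens space, possibly $S^3$. The Cyclic Surgery Theorem
\cite{CGLS} gives $\Delta(\mu,\alpha)\le 1$ when $\pi_1(M(\alpha))$ is
cyclic, and Boyer and Zhang \cite{BZ1} obtained $\Delta(\mu,\alpha)\le 2$
when it is finite. They also treated the Seifert fillings which do not fibre
over a sphere with three cone points \cite{BZ2}. For those which do, Ben
Abdelghani and Boyer \cite{BB} computed the Culler--Shalen seminorms of
$\alpha$, and Mattman \cite{Ma} used their computation to determine the
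seminorms of the $(-2,3,n)$ pretzel knots. However, the norm of $\alpha$
grows with the orders of the cone points, so by itself it yields no uniform
bound on the distance.

In this article we show that $\Delta(\mu,\alpha)\le 2$ for every non-Haken
Seifert filling $M(\alpha)$. Martelli and Petronio \cite{MP} found
infinitely many examples at distance two, so this is best possible. As far
as we know, the only earlier bounds in this generality are those valid for
all exceptional slopes, namely the bound $8$ of Lackenby and Meyerhoff
\cite{LM} and its refinement in \cite{GHMTY}. The problem is one of the
undetermined entries in Dunfield's table of distances \cite{D}.

The new ingredient is that the characters of a Seifert filling, however
numerous, are all real and all carry the same sign. We realize them as one
fibre of a proper function $h$ on a curve of representations of $\pi_1(M)$.
The number of complex points in a fibre and the signed number of real points
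are both constant. They agree for one fibre, so every fibre over the real
line consists of real points. At distance three or more, this property
spreads to infinitely many other slopes, and that contradicts Thurston's
hyperbolic Dehn surgery theorem.

Several of our tools have earlier sources. The signs come from Heegaard
splittings, as in Casson's invariant \cite{AM}. Fintushel and Stern
\cite{FS} showed that they agree for the $\mathrm{SU}(2)$-representations of
a Brieskorn sphere; see also Freed's torsion calculation \cite{F}. The idea
of counting $\mathrm{SU}(2)$- and $\SL_2(\R)$-characters together, after
resolving the reducible ones, is due to Dunfield and Rasmussen \cite{DR}.
The resolution we use is modelled on that of Seshadri \cite{S}.

Section 1 sets up notation, states the results and outlines the rest of the
paper.

\section{Preliminaries, Results, and Outline}

\subsection*{The two slopes}

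We call a closed orientable manifold \emph{small Seifert} if it is Seifert
fibred over $S^2$ with at most three cone points \emph{and has finite first
homology}. Such a manifold is irreducible and non-Haken.

Throughout, $M$ is as in the introduction, $M(\mu)$ is a lens space,
$M(\alpha)$ is small Seifert, and $q=\Delta(\mu,\alpha)\ge 2$. In particular
$b_1(M)=1$, and by the Cyclic Surgery Theorem the base of $M(\alpha)$ has
three cone points. We write $\pi=\pi_1(M)$ and use additive notation for
$L=\pi_1(\partial M)$.

\begin{lemma}\label{lembdy}
Neither $\mu$ nor $\alpha$ is a boundary slope.
\end{lemma}

\begin{proof}
By \cite[Theorem 2.0.3]{CGLS}, if $\delta$ is a boundary slope, then
$M(\delta)$ is Haken, a connected sum of two lens spaces, or
$S^2\times S^1$, or else $M$ contains a closed surface which is
incompressible in every filling at distance greater than one from $\delta$.
None of these holds for $\delta=\mu$ or $\delta=\alpha$.
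\end{proof}

Complete $\alpha$ to a basis $\alpha,\beta$ of $L$ with
$\mu=q\beta-j\alpha$. Adding a multiple of $\alpha$ to $\beta$, we arrange
that $0<j<q$. Put $\gamma=\alpha-\beta$ and $i=q-j$. Then
\begin{equation}\label{eqbasis}
\alpha=\beta+\gamma,\qquad \mu=i\beta-j\gamma,\qquad i,j\ge 1,\qquad i+j=q .
\end{equation}

\subsection*{Full representations}

Let $V=\C^3$, let $Q$ be a symmetric $3\times 3$ matrix and let $Q^\sharp$
be its adjugate. Make $A_Q=\C\oplus V$ into an algebra by the rule
\[
vu=-v^TQ^\sharp u+Q(v\times u)\qquad (u,v\in V).
\]
For $Q=I$ this is the complex quaternion algebra, which is $M_2(\C)$. An
element $g\in\GL_3$ gives an isomorphism from $A_Q$ to $A_{Q'}$, where
$Q'=gQg^T/\det g$. The invertible $Q$ form one dense orbit, so every $A_Q$
is associative and satisfies the trace identities of $2\times2$ matrices.
Here $a+v$ has trace $2a$, \emph{vector part} $v$, and norm
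$a^2+v^TQ^\sharp v$. Let $G_Q$ be the group of elements of norm one. The
same definitions apply over any commutative $\C$-algebra.

A \emph{full representation} of a group $\Gamma$ is a pair $(Q,\rho)$, taken
up to the action of $\GL_3$, where $\rho:\Gamma\to G_Q$ is a homomorphism
whose image spans $A_Q$. Using $G_Q/\{\pm1\}$ instead, we obtain
\emph{full projective representations}. We call either kind \emph{real} if
it has a representative with real entries. The full representations with
$\det Q\ne0$ are exactly the irreducible $\SL_2(\C)$-characters. The others
lie over reducible characters.

\subsection*{The function $h$}

Suppose that $\rho(\mu)$ has vector part $v\ne 0$ and that $\rho(L)$ lies in
the span of $1$ and $v$. This holds for every irreducible
$\rho:\pi\to\SL_2(\C)$, because $\pi_1(M(\mu))$ is cyclic. For $\delta\in L$
write
\[
\rho(\delta)=c_\delta+s_\delta v .
\]
Then $s_\mu=1$, $c_{-\delta}=c_\delta$, $s_{-\delta}=-s_\delta$, and
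\begin{equation}\label{eqadd}
s_{\delta+\epsilon}=s_\delta c_\epsilon+c_\delta s_\epsilon,\qquad
c_\delta^2-(c_\mu^2-1)s_\delta^2=1 .
\end{equation}
In terms of the functions $f_\delta=4c_\delta^2-4$ which define the
Culler--Shalen seminorms, $s_\delta^2=f_\delta/f_\mu$. Wherever
$s_\beta s_\gamma\neq0$ we set
\[
h=\frac{c_\beta}{s_\beta}+\frac{c_\gamma}{s_\gamma}
 =\frac{s_\alpha}{s_\beta s_\gamma}.
\]

\subsection*{Results and Outline of the paper}

The first two propositions concern closed manifolds. They define the signs
and show that these agree on a Seifert space.

\begin{prop}\label{prpJ}
A Heegaard splitting of a closed oriented $3$-manifold $Y$ determines a
function $J_Y$ on the set of full projective representations of $\pi_1(Y)$.
It is real at real points, and it is non-zero exactly at the points with no
non-trivial first order deformation. Up to multiplication by a non-zero real
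constant, it depends only on $Y$.
\end{prop}

\begin{prop}\label{prpsign}
Let $Y$ be small Seifert with three cone points. Then $\pi_1(Y)$ has
finitely many full projective representations. They are all real, and the
values of $J_Y$ on them are non-zero and of one sign.
\end{prop}

The next proposition describes $h$ near a point, possibly ideal, of a curve
of representations. Let $K=\C((t))$, with valuation $\nu$ and valuation ring
$\cO$.

\begin{prop}\label{prpval}
Let $(Q,\rho)$ be a full projective representation of $\pi$ over $K$.
Suppose its restriction to $L$ lifts to a homomorphism
$\delta\mapsto c_\delta+s_\delta v$ as above, with $s_\beta s_\gamma\ne0$.
\begin{enumerate}
\item If all traces lie in $\cO$, then $(Q,\rho)$ has a representative over
$\cO$ whose reduction modulo $t$ is full and has $v\neq0$. All $s_\delta$
lie in $\cO$, and $\nu(h)<0$ unless $s_\beta$ and $s_\gamma$ are units.
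\item If some trace is not in $\cO$ but all $c_\delta$ are, then all
$s_\delta$ lie in $\cO$ and $\nu(h)<0$.
\item If some $c_\delta$ is not in $\cO$, then $\nu(h)<0$.
\end{enumerate}
\end{prop}

Together these give the central fact.

\begin{prop}\label{prpreal}
Let $X$ be an irreducible curve of $\SL_2(\C)$-characters of $\pi$ which
contains an irreducible character and on which $h$ is a non-constant
rational function. Then $X$ is invariant under complex conjugation. On its
smooth projective model $\tX$, the set $h^{-1}(\R\cup\{\infty\})$ is the set
of real points, and $h$ is unramified there.
\end{prop}

Applying this to the canonical curve, we obtain our Main Theorem.

\begin{theorem}\label{thmM}
Let $M$ be a compact orientable $3$-manifold with torus boundary whose
interior is hyperbolic of finite volume. If $M(\mu)$ is $S^3$ or a lens
space and $M(\alpha)$ is small Seifert, then $\Delta(\mu,\alpha)\le2$.
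\end{theorem}

The argument also constrains the case of equality.

\begin{prop}\label{prptwo}
Suppose that $\Delta(\mu,\alpha)=2$ in Theorem~\ref{thmM}. Then neither of
the slopes $(\alpha\pm\mu)/2$ gives a hyperbolic filling. Moreover, $M$ has
a boundary slope $\sigma$ such that $\Delta(\sigma,\alpha)=1$ and
$\Delta(\sigma,\mu)\ge3$.
\end{prop}

Sections 2 to 5 contain the proofs of Propositions~\ref{prpJ} to
\ref{prpreal}, in that order. Section 6 proves the Main Theorem. In Section
7 we prove Proposition~\ref{prptwo}, check that the bound is sharp, and
specialize to knots.

\section{Proof of Proposition~\ref{prpJ}}

We follow Casson's construction, with full representations in place of
irreducible $\mathrm{SU}(2)$-representations and with volume forms in place
of orientations. All the varieties and isomorphisms below are defined over
$\R$. On any space of full representations, the spaces $V$ form a vector
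bundle, and we denote its determinant by $\Lambda$.

\begin{lemma}\label{lemfree}
The full representations of the free group of rank $k\ge 2$ form a smooth
variety $\cF_k$ of dimension $3k-3$, in which $\det Q\neq0$ is dense. There
is an isomorphism $\det T\cF_k\cong\Lambda^{k-2}$ which is invariant under
changing the signs of the generators. For $k\ge3$ any two such isomorphisms
differ by a constant.
\end{lemma}

\begin{proof}
The norm is a quadratic form, so its differential does not vanish on $G_Q$.
Thus the $G_Q$ form a smooth family over the space of all $Q$. The form
$dv_1\,dv_2\,dv_3/a$ extends to a nowhere zero volume form on $G_Q$, and it
is invariant under $x\mapsto-x$.

Near any full representation we can choose three words whose vector parts
are a basis of $V$. Requiring this to be the standard basis gives a slice
for $\GL_3$, and shows that the action is free and proper. So the quotient
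$\cF_k$ is smooth of dimension $6+3k-9$. The matrix $Q$ lies in
$S^2V\otimes\Lambda^{-1}$, which has determinant $\Lambda^{-2}$. Each factor
$G_Q$ contributes $\Lambda$, and the Lie algebra of $\GL_3$ has trivial
determinant. This gives the isomorphism.

Two isomorphisms differ by a nowhere zero regular function. Pull it back to
the irreducible locus of $\SL_2(\C)^k$. The complement of that locus has
codimension $k-1\ge2$, so the function extends to a unit on $\SL_2(\C)^k$.
It is therefore constant.
\end{proof}

Let $H$ be a handlebody of genus $g\ge3$ with boundary $\Sigma$, and let
$\Sigma^*$ be $\Sigma$ minus an open disc. Choose a basis $x_k,y_k$ of
$\pi_1(\Sigma^*)$ such that the boundary loop is $\partial=\prod[x_k,y_k]$
and the $y_k$ normally generate the kernel of the map to $\pi_1(H)$. Let
$\cZ_H\subset\cF_{2g}$ be the set where $\rho(y_k)=\pm1$ for all $k$. It
consists of $2^g$ copies of $\cF_g$, so $\det T\cZ_H\cong\Lambda^{g-2}$. A
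different basis of $\pi_1(H)$ changes the identification of each copy by one
fixed automorphism of $\cF_g$ and by sign changes. By Lemma~\ref{lemfree},
it multiplies the isomorphism by the same constant on every copy.

\begin{lemma}\label{lemsurf}
There is a unique regular section $\Xi$ of $\bigwedge^2V$ over $\cF_{2g}$
such that $\rho(\partial)$ has vector part $Q\Xi$. It vanishes on $\cZ_H$,
and its derivative is surjective there.
\end{lemma}

\begin{proof}
We identify $\bigwedge^2V$ with $\C^3$ by the cross product. Consider the
expressions $(\det Q)a+Q\xi$, where $a$ and $\xi$ are regular functions of
$(Q,\rho)$. The formulas
\[
(Q\xi)u=-(\det Q)\,\xi^Tu+Q(Q\xi\times u),\qquad (\det Q)u=Q(Q^\sharp u),
\]
and the analogous one for $u(Q\xi)$, show that they form a two-sided ideal.
This ideal contains $vu-uv=2Q(v\times u)$, and hence $\rho(\partial)-1$. So
$\Xi$ exists. Since $\det Q\ne 0$ is dense, $\Xi$ is unique and equivariant,
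and it vanishes on $\cZ_H$.

At a point of $\cZ_H$, write $\rho(x_k)=a+v$ and deform $\rho(y_k)$ to
$\pm(1+\varepsilon u)$. The first order change in $\rho(\partial)$ is
$(vu-uv)(a-v)$. So the change in $\Xi$ is
\[
2(a\xi-Q\xi\times v),\qquad\text{where }\xi=v\times u .
\]
If $v\neq 0$, the map $\xi\mapsto a\xi-Q\xi\times v$ preserves the plane
$v\times V$ and has determinant $a^2+v^TQ^\sharp v=1$ on it. (This is clear
for $Q=I$, and follows in general by equivariance and density.) Thus the
image of $d\Xi$ contains $v\times V$. The $\rho(x_k)$ generate $A_Q$, so two
of them have independent vector parts. The two resulting planes span
$\bigwedge^2V$.
\end{proof}

Put $\cZ=\{\Xi=0\}$. Near $\cZ_H$ it is smooth of dimension $6g-6$, and
\[
\det T\cZ\cong\Lambda^{2g-2}\otimes\Lambda^{-2}=\Lambda^{2g-4}.
\]

Now let $Y=H\cup_\Sigma H'$. The points of $\cZ_H\cap\cZ_{H'}$ are the lifts
to $\pi_1(\Sigma^*)$ of the full projective representations of $\pi_1(Y)$.
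At such a point define
\[
J_Y=\det\bigl(T\cZ_H\oplus T\cZ_{H'}\longrightarrow T\cZ\bigr).
\]
This is a number, because both sides have determinant $\Lambda^{2g-4}$. It
does not depend on the lift, because sign changes preserve $\Xi$ and all our
isomorphisms. It is real at real points. It is non-zero exactly when
$T\cZ_H\cap T\cZ_{H'}$, the space of first order deformations, is zero. By
Lemma~\ref{lemfree}, changing the bases multiplies $J_Y$ by a real constant.

By the Reidemeister--Singer theorem, it remains to consider a stabilization.
This adds generators $x,y$, with $y$ trivial in $H$ and $x$ trivial in $H'$,
and replaces $\partial$ by $\partial[x,y]$. At an intersection point both
$\rho(x)$ and $\rho(y)$ are $\pm1$. So $T\cF_{2g}$ acquires two summands
$V$, on which $d\Xi$ vanishes. One of them is added to $T\cZ_H$ and the
other to $T\cZ_{H'}$. Hence $J_Y$ changes by a sign which does not depend on
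the point. \qed

\section{Proof of Proposition~\ref{prpsign}}

We first express $J_Y$ as a derivative along a curve of representations of a
knot exterior in $Y$. We then apply this to the exceptional fibres. The same
formula will be applied to $M$ in Section 5.

For the moment, let $N$ be any compact oriented $3$-manifold with torus
boundary, and let $\mu,\lambda$ be any basis of $L=\pi_1(\partial N)$.
Choose a Heegaard splitting $N=H\cup_\Sigma C$ of genus $g\ge3$, where $C$
is a compression body. Then $\pi_1(C)$ is the free product of $L$ with a
free group on generators $z_1,\dots,z_{g-1}$.

Let $\cW_\mu$ be the space of full representations of $\pi_1(C)$ for which
$\rho(\mu)$ has vector part $v\ne0$ and $\rho(L)$ lies in the span of $1$
and $v$. Restriction to $\langle\mu,z_1,\dots,z_{g-1}\rangle$ is a smooth
map $\cW_\mu\to\cF_g$. Its fibres are the conics
$c_\lambda^2-(c_\mu^2-1)s_\lambda^2=1$, on which $ds_\lambda/c_\lambda$
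extends to a nowhere zero form. So $\cW_\mu$ is smooth of dimension $3g-2$,
and we have an isomorphism
\[
\omega_\mu:\det T\cW_\mu\longrightarrow\Lambda^{g-2}.
\]
Restriction to $\Sigma^*$ maps $\cW_\mu$ into $\cZ$, because $Q\Xi=0$ on
$\cW_\mu$ and $\det Q\ne0$ is dense there.

Let $\cX(N)\subset\cW_\mu$ be the preimage of $\cZ_H$. Its points are lifts
of full projective representations of $\pi_1(N)$. For a function $\varphi$
on $\cW_\mu$ defined near a point of $\cX(N)$, put
\[
\Jac(\varphi)=\det\bigl(T\cW_\mu\longrightarrow (T\cZ/T\cZ_H)\oplus\C\bigr),
\]
where the second component of the map is $d\varphi$. Both sides have
determinant $\Lambda^{g-2}$, so this is a number. It is non-zero exactly
when $\cX(N)$ is cut out transversally at the point and $\varphi$ is a local
coordinate on this curve. In that case
$\Jac(\psi)=\Jac(\varphi)\,d\psi/d\varphi$ for every $\psi$.

\begin{lemma}\label{lemfill}
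Let $\kappa,\alpha$ be a basis of $L$. At the points of $\cX(N)$ where
$s_\alpha=0$, we have $s_\kappa\ne0$ and
\[
\Jac(s_\alpha/c_\alpha)=b\,s_\kappa^2\,J_{N(\alpha)},
\]
where $b$ is a non-zero real constant which does not depend on the point.
\end{lemma}

\begin{proof}
At such a point $\rho(\alpha)=\pm1$ and $\rho(\mu)\neq\pm1$, so
$s_\kappa\neq0$. Hence $\cW_\mu$ and $\cW_\kappa$ coincide near it. We claim
that $\omega_\kappa=\pm s_\kappa\omega_\mu$, with a fixed sign. It is enough
to check this generically, with $Q=I$. Write
$\rho(\delta)=\cos\theta_\delta+u\sin\theta_\delta$, where $u$ lies on the
unit quadric, and let $du$ be the area form of that quadric. The part of
$\omega_\mu$ which involves $L$ is
\[
\sin^2\theta_\mu\,d\theta_\mu\wedge du\wedge
\frac{d\theta_\lambda}{\sin\theta_\mu}
=\sin\theta_\mu\,d\theta_\mu\wedge d\theta_\lambda\wedge du .
\]
The claim follows, since $s_\kappa=\sin\theta_\kappa/\sin\theta_\mu$ and
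$d\theta_\kappa\wedge d\theta_\alpha=\pm d\theta_\mu\wedge d\theta_\lambda$.

On $\cW_\kappa$ the form along the conics is $ds/c_\alpha$, where
$s=s_\alpha/s_\kappa$. The hypersurface $s=0$ is an open subset of
$\cZ_{H'}$, where $H'$ is the union of $C$ with the filling solid torus.
Therefore the Jacobian of $s/c_\alpha$, computed with $\omega_\kappa$, is a
constant multiple of $J_{N(\alpha)}$. Passing from $\omega_\kappa$ to
$\omega_\mu$ contributes one factor $s_\kappa$, and passing from $s$ to
$s_\alpha$ contributes another.
\end{proof}

Now let $Y$ be small Seifert with cone points of orders $n_1,n_2,n_3$, and
let $N$ be the exterior of the third exceptional fibre. The group $\pi_1(N)$
is generated by the other two exceptional fibres, and the regular fibre $f$
is a power of each of them. Choose $x_1,x_2\in\pi_1(N)$ so that
\[
\pi_1(N)/\langle f\rangle=\langle x_1,x_2\mid x_1^{n_1},x_2^{n_2}\rangle
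\]
and so that $x_3=x_1x_2$ and $f$ form a basis of $\pi_1(\partial N)$. Then
$Y=N(\alpha)$, where $\alpha=x_3^{n_3}f^m$ for some $m$.

\medskip\noindent\emph{Step 1: the representations.}
A full projective representation of $\pi_1(Y)$ has
$\operatorname{rank}Q\geq2$. Otherwise $Q^\sharp=0$ and every element has
the form $\pm(1+v)$. The class of $v$ in $V/QV$ then defines a non-zero
homomorphism from $\pi_1(Y)$ to a vector space, contrary to $b_1(Y)=0$.

When $\operatorname{rank}Q\ge2$, the equations $Q(v\times u)=0$ for all $u$
force $v=0$, and this remains so over $\C[\varepsilon]/(\varepsilon^2)$. A
lift of $\rho(f)$ is, up to sign, a power of each of two generators of
$A_Q$, so it is central. Thus $\rho(f)=\pm1$. The same holds for any first
order deformation of a full projective representation of $\pi_1(N)$ with
$\operatorname{rank}Q\ge2$.

Next, the traces $t_1,t_2,t_3$ of $x_1,x_2,x_3$ identify $\cF_2$ with
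$\C^3$. Indeed, if $\rho(x_k)=a_k+v_k$, then fullness means that
$v_1,v_2,Q(v_1\times v_2)$ is a basis of $V$. In this basis the last column
of $Q$ is $(0,0,1)^T$, the norm conditions determine $Q_{11}$ and $Q_{22}$,
and $a_1,a_2,Q_{12}$ are free. Each of the three $\rho(x_k)$ has non-zero
vector part. So the relation $\rho(x_k)^{n_k}=\pm1$ says that $t_k$ is one
of the simple roots
\begin{equation}\label{eqroots}
2\cos(l\pi/n_k),\qquad 0<l<n_k,
\end{equation}
of a Chebyshev polynomial.

The full projective representations of $\pi_1(Y)$ are therefore given by all
the triples of numbers (\ref{eqroots}), up to changing the signs of $x_1$
and $x_2$. They are real and have no first order deformations, so
$J_Y\neq0$ at each of them.

\medskip\noindent\emph{Step 2: the signs.}
Fix $t_1,t_2$ as in (\ref{eqroots}) and let $t_3=2\cos\theta$, with
$0<\theta<\pi$. This is a path of real full projective representations of
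$\pi_1(N)$. Taking $\mu=x_3$, we lift it to a path in $\cX(N)$ with
$c_\mu=\cos\theta$. We have $\operatorname{rank}Q\ge2$ along the path
because $t_1\ne\pm2$. By Step 1, a first order deformation is determined by
the change in $\theta$. Hence $\Jac(\theta)$ is real and nowhere zero along
the path, and it has constant sign.

On the path, $s_\alpha/c_\alpha=\tan(n_3\theta)/\sin\theta$. At each zero of
this function its derivative is $n_3/\sin\theta>0$. By Lemma~\ref{lemfill},
$J_Y$ has the same sign at any two triples which differ only in $t_3$.

By Proposition~\ref{prpJ}, we may equally compute $J_Y$ from the exterior of
either of the other exceptional fibres. So the sign is also unchanged when
only $t_1$, or only $t_2$, is altered. It is therefore constant. \qed

\section{Proof of Proposition~\ref{prpval}}

We return to the manifold $M$. The second part of the proposition depends on
the following lemma, which allows us to dispense with any hypothesis on
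closed essential surfaces in $M$.

\begin{lemma}\label{lemtree}
Let $\pi$ act without inversions on a simplicial tree, so that $L$ fixes a
vertex but $\pi$ does not. Then $\beta$ or $\gamma$ is at distance one from
$\mu$ and fixes a vertex which is not fixed by $\mu$.
\end{lemma}

\begin{proof}
Consider equivariant maps from the universal cover of $M$ to the tree which
are transverse to the midpoints of the edges and send no boundary point to a
midpoint. They exist because $L$ fixes a vertex. Each determines a non-empty
closed surface $S$ in the interior of $M$. Choose the map to minimize first
the sum of the squares of the genera of the components of $S$, and then the
number of components. The usual modifications \cite[Section 1.3]{CGLS} show
that every component is incompressible, of positive genus, and not boundary
parallel. Every component separates, since $H_2(M)=0$.

Neither $M(\mu)$ nor $M(\alpha)$ is Haken. So each component of $S$
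compresses in both fillings, on the side containing $\partial M$. Wu
\cite[Theorem 1]{W} proved that an incompressible surface which compresses
in two fillings at distance at least two is joined to $\partial M$ by an
incompressible annulus. After removing trivial curves of intersection with
$S$ and passing to a subannulus, we have such an annulus $A$ from
$\partial M$ to a component $S_0$ of $S$, with interior disjoint from $S$.
Let $\delta$ be its slope on $\partial M$.

By \cite[Theorem 2.4.3]{CGLS}, $S_0$ remains incompressible in every filling
at distance greater than one from $\delta$. Since $q\ge 2$, it follows that
$\Delta(\delta,\mu)=\Delta(\delta,\alpha)=1$. Thus $\pm\delta=\beta+k\alpha$
with $|qk+j|=1$. So $k$ is $0$ or $-1$, and $\delta$ is $\beta$ or $\gamma$.

Lift $A$ so that it meets the boundary plane stabilized by $L$. The adjacent
lift of $S_0$ maps to the midpoint of an edge $e$, which is fixed by
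$\pi_1(S_0)$ and hence by $\delta$. We claim that $\mu$ does not fix $e$.

Suppose it does. Let $U$ be a regular neighbourhood of
$S_0\cup A\cup\partial M$ in the side of $S_0$ containing $\partial M$, and
let $S_1$ be its remaining boundary component. Then $U$ is the exterior of a
level curve in $S_0\times[0,1]$, and $\delta$ is the slope given by the
level surface. In particular $S_1\cong S_0$. The group $\pi_1(U)$ is
generated by $\pi_1(S_0)$ and $L$, so it fixes $e$. We can therefore
homotope the equivariant map so that the lifts of $U$ are pushed across the
midpoints of the translates of $e$. This replaces $S_0$ by $S_1$. The new
surface is again minimal, so $S_1$ is incompressible in $M$.

Since $\Delta(\delta,\mu)=1$, filling $U$ along $\mu$ gives
$S_0\times[0,1]$. Hence $S_0$ is incompressible on both sides in $M(\mu)$,
which is impossible. This proves the claim, and one of the endpoints of $e$
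is the required vertex.
\end{proof}

We also need a consequence of (\ref{eqadd}).
\begin{quote}
$(*)$ Suppose that all $c_\delta$ and $s_\delta$ lie in $\cO$, and let
$\delta,\epsilon$ be a basis of $L$. If $s_\delta$ is not a unit, then
$c_\delta$ and $s_\epsilon$ are units.
\end{quote}
The statement about $c_\delta$ is immediate. If $s_\delta$ and $s_\epsilon$
were both non-units, then $s_\mu=1$ would be one too. In the situation of
$(*)$, it follows that $\nu(h)<0$ unless $s_\beta$ and $s_\gamma$ are both
units.

\medskip\noindent\textbf{Case 1:} All traces lie in $\cO$.

By the trace identities, the $\cO$-span of the image of $\rho$ is finitely
generated. It is therefore a subring of the form $\cO\oplus V_0$, where
$V_0$ is a lattice in $V$. In a basis of $V_0$ the matrix $Q$ is integral,
because $2Q(v\times u)=vu-uv$. The reduction of $\rho$ modulo $t$ is full by
construction. If $v$ reduced to zero, the reduction would factor through the
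cyclic group $\pi_1(M(\mu))$, and its image would span a space of dimension
at most two. So $v$ is primitive in $V_0$. Since $s_\delta v\in V_0$, we
have $s_\delta\in\cO$ for all $\delta$. Now apply $(*)$.

\medskip

In the other two cases we use a representation into $\mathrm{PSL}_2$ of a
finite extension of $K$ with the same traces as $\rho$. If $\det Q\ne0$,
this is $\rho$ itself. If $\det Q=0$, then $QV$ is an ideal with commutative
quotient, so $A_Q$ has a homomorphism $\chi$ to a finite extension of $K$,
and we use $\operatorname{diag}(\chi,\chi^{-1})$. As some trace is not
integral, $\pi$ acts on the Bruhat--Tits tree without a fixed vertex.

\medskip\noindent\textbf{Case 2:} Some trace is not in $\cO$, but all
$c_\delta$ are.

If $\det Q=0$, then $\nu\circ\chi$ is a non-zero homomorphism
$\pi\to\mathbb Q$ vanishing on $L$. This is impossible because
$H_1(M(\mu))$ is finite. So $\det Q\ne0$. The vertices of the tree are the
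maximal orders, and $\delta\in L$ fixes one of them exactly when it contains
$s_\delta v$. Every element of $L$ fixes a vertex, so $L$ does. By
Lemma~\ref{lemtree}, there is $\delta\in\{\beta,\gamma\}$ such that
$\delta,\mu$ is a basis of $L$ and $\nu(s_\delta)>\nu(s_\mu)=0$. By
(\ref{eqadd}), $s_\epsilon\in\cO$ for every $\epsilon\in L$. By $(*)$,
$\nu(h)<0$.

\medskip\noindent\textbf{Case 3:} Some $c_\delta$ is not in $\cO$.

Then $c_\delta^2-1$ is a non-zero square in $K$, and hence $c_\mu^2-1=r^2$
for some $r\in K^*$. The eigenvalues $e_\delta=c_\delta+s_\delta r$ define a
homomorphism $L\to K^*$, and $w(\delta)=\nu(e_\delta)$ is a non-zero
homomorphism $L\to\Z$. An element $\delta$ fixes a vertex exactly when
$w(\delta)=0$. So the kernel of $w$ is a boundary slope
\cite[Section 1.3]{CGLS}, and $w(\mu)$ and $w(\alpha)$ are non-zero by
Lemma~\ref{lembdy}. Now
\begin{equation}\label{eqh}
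\frac1h=\frac{(e_\beta-e_\beta^{-1})(e_\gamma-e_\gamma^{-1})}
{(e_\alpha-e_\alpha^{-1})(e_\mu-e_\mu^{-1})},
\end{equation}
so that $-\nu(h)\ge|w(\alpha)|+|w(\mu)|-|w(\beta)|-|w(\gamma)|$.

If $w(\beta)w(\gamma)\ge0$, the right side equals $|w(\mu)|\geq 1$. If
$w(\beta)w(\gamma)<0$, let $m$ be the smaller of $|w(\beta)|$ and
$|w(\gamma)|$. The larger is then $m+|w(\alpha)|$, and (\ref{eqbasis}) gives
$|w(\mu)|=i|w(\beta)|+j|w(\gamma)|\ge qm+|w(\alpha)|$. Hence
\begin{equation}\label{eqorder}
-\nu(h)\ \ge\ |w(\mu)|-2m\ \ge\ (q-2)m+|w(\alpha)|\ \ge\ 1 .
\end{equation}
This completes the proof of the proposition. \qed

\section{Proof of Proposition~\ref{prpreal}}

Apply the construction of Section 3 to $M$ and the cyclic slope $\mu$. Let
$\cW\subset\cW_\mu$ and $\cX\subset\cX(M)$ be the open sets where
$s_\beta s_\gamma\ne0$. By Proposition~\ref{prpval}, a $K$-point of $\cX$
with $h\in\cO$ extends to an $\cO$-point. Thus $h:\cX\to\C$ is proper.

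\medskip\noindent\emph{The fibre over $0$.}
Where $h=0$ we have $\rho(\alpha)=c_\alpha=\pm1$, so each such point is a
lift of a full projective representation of $\pi_1(M(\alpha))$. There
$s_\gamma=-c_\alpha s_\beta$, and so
$dh=-s_\beta^{-2}\,d(s_\alpha/c_\alpha)$. Lemma~\ref{lemfill}, with
$\kappa=\beta$, gives
\[
\Jac(h)=-b\,J_{M(\alpha)} .
\]
By Proposition~\ref{prpsign}, the fibre consists of a finite number $d$ of
points. They are all real, and $\Jac(h)$ is non-zero and of the same sign at
all of them.

\medskip\noindent\emph{The complex count.}
By properness, each component of $\cX$ maps either to a point or onto $\C$.
A component of the second kind meets the fibre over $0$. So it is a curve,
and $\Jac(h)$ does not vanish identically on it. The union of these curves
is finite of degree $d$ over $\C$. Hence, for all but finitely many
$\ell\in\C$, the fibre $h^{-1}(\ell)$ consists of exactly $d$ points, with
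$\Jac(h)\neq0$ at each.

\medskip\noindent\emph{The real count.}
Take such an $\ell$ in $\R\setminus\{0\}$, and let $I$ be the closed
interval between $0$ and $\ell$. The set $\cX(\R)\cap h^{-1}(I)$ is compact.
Near it we have a map of real manifolds $\cW(\R)\to\cZ(\R)$, whose
restriction to each of the levels $h=0$ and $h=\ell$ is transverse to
$\cZ_H(\R)$. Perturb the map slightly, in a compact set disjoint from these
two levels, to make it transverse to $\cZ_H(\R)$ over all of $I$.

The preimage of $\cZ_H(\R)$ over $I$ is now a compact $1$-manifold. It is
oriented, because the tangent bundle of $\cW(\R)$ and the normal bundle of
$\cZ_H(\R)$ both have determinant $\Lambda^{g-2}$. Its boundary consists of
the real points of the two fibres. At each of them, the sign of $\Jac(h)$
records whether $h$ increases in the direction of the orientation. Therefore
\[
\sum_{x\in\cX(\R),\ h(x)=\ell}\operatorname{sign}\Jac(h)
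=\sum_{x\in\cX(\R),\ h(x)=0}\operatorname{sign}\Jac(h)=\pm d .
\]
The fibre over $\ell$ has only $d$ points, so all of them are real.

\medskip

Now let $X$ be as in the proposition. All but finitely many of its points
are points of $\cX$. So for all but finitely many real $\ell$, the fibre of
$h:\tX\to\C\cup\{\infty\}$ over $\ell$ consists of real characters. In
particular $X$ has infinitely many real points and is invariant under
conjugation. Since $h$ is an open map, every point of
$h^{-1}(\R\cup\{\infty\})$ is a limit of real points, and so is real. The
converse holds because $h$ is defined over $\R$. Finally, at a ramification
point the preimage of $\R\cup\{\infty\}$ would contain several arcs, whereas
the real locus of $\tX$ is a $1$-manifold. \qed

\section{Proof of Main Theorem}

Let $X_0$ be the canonical curve, that is, the component of the
$\SL_2(\C)$-character variety through a lift of the holonomy of $M$. For
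$\delta\neq0$ the function $c_\delta$ is non-constant on $X_0$
\cite[Proposition 1.1.1]{CGLS}. So $s_\beta s_\gamma$ is not identically
zero, and Proposition~\ref{prpval} applies at each point of $\tX_0$.

Let $P$ be the set of points of $\tX_0$ at which some $c_\delta$ has a pole.
It is non-empty, and each of its points has a homomorphism $w:L\to\Z$ as in
Case 3 of Section 4. The function $h$ has a pole at each point of $P$, so it
is non-constant. By Proposition~\ref{prpreal}, all its poles are real and
simple.

\begin{lemma}\label{lemopp}
At some point of $P$ we have $w(\beta)w(\gamma)<0$.
\end{lemma}

\begin{proof}
Suppose not. We first show that $w(\beta)w(\gamma)>0$ at each $x\in P$. If,
say, $w(\beta)=0$, then $e_\beta(x)$ is a root of unity, by the theorem of
\cite[Section 5]{CCGLS} on the eigenvalues of a boundary slope at an ideal
point. It is also real, since $x$ is real and $r=\sqrt{c_\mu^2-1}$ is real
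at nearby real points. So $e_\beta(x)=\pm1$. By (\ref{eqh}), $h$ then has a
pole of order at least $|w(\mu)|+1\ge2$, which is a contradiction.

For $n\ge0$ put $\gamma_n=\gamma+n\beta$ and
\[
h_n=\frac{c_\beta}{s_\beta}+\frac{c_{\gamma_n}}{s_{\gamma_n}}
=\frac{s_{\gamma_{n+1}}}{s_\beta s_{\gamma_n}} .
\]
Thus $h_0=h$. The identity
$s_{\gamma_n}=s_{\gamma_{n+1}}c_\beta-c_{\gamma_{n+1}}s_\beta$ gives
\begin{equation}\label{eqrec}
h_{n+1}=\frac{2c_\beta}{s_\beta}-\frac1{s_\beta^2\,h_n}.
\end{equation}
Let $X_+\subset\tX_0$ be the set where $\Imag h>0$. The complement of the
real locus is the union of $X_+$ and its conjugate.

\medskip\noindent\emph{Claim.} For every $n$, the function $h_n$ maps $X_+$
into the upper half plane.

\medskip

Assume this for some $n$. Then the zeros and poles of $h_n$ are real and
simple, as at the end of Section 5. We examine the poles of $h_{n+1}$.
Outside $P$ all the $c_\delta$ and $s_\delta$ are regular, by
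Proposition~\ref{prpval}, and $(*)$ applies. So there are three kinds of
pole.
\begin{itemize}
\item At a point of $P$, the function $c_\delta/(rs_\delta)$ has the value
$-\operatorname{sign}w(\delta)$ whenever $w(\delta)\ne0$. This value is the
same for $\beta$ and all the $\gamma_n$. Hence $h_{n+1}/h_n$ has the value
$1$.
\item At a zero of $s_\beta$ outside $P$, neither $s_{\gamma_n}$ nor
$s_{\gamma_{n+1}}$ vanishes. Again $h_{n+1}/h_n$ has the value $1$.
\item At a zero of $s_{\gamma_{n+1}}$ outside $P$, neither $s_\beta$ nor
$s_{\gamma_n}$ vanishes. So $h_n=0$, the point is real, and $s_\beta^2>0$
there.
\end{itemize}
Take $z=-1/h_n$ in the first two cases and $z=h_n$ in the third. Then $z$ is
a real local coordinate at a real point, and $X_+$ is given locally by
$\Imag z>0$. Using (\ref{eqrec}) in the third case, we find that
\[
h_{n+1}=-\frac az+(\text{a real holomorphic function of }z),\qquad a>0 .
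\]
Thus $\Imag h_{n+1}$ is harmonic on $X_+$, and its lower limit at every
boundary point of $X_+$ is non-negative. Since $h_{n+1}$ is not constant,
the minimum principle proves the claim.

It follows that the zeros of every $h_n$ are real. But by Thurston's
hyperbolic Dehn surgery theorem \cite{T}, for large $n$ the manifold
$M(\gamma_{n+1})$ is hyperbolic and its holonomy lifts to a character on
$X_0$. There $s_{\gamma_{n+1}}=0$, so $h_n=0$. This character is not real,
since a cocompact Kleinian group is not conjugate into $\mathrm{SO}(3)$ or
$\mathrm{PSL}_2(\R)$. This contradiction proves the lemma.
\end{proof}

At the point given by Lemma~\ref{lemopp}, the pole of $h$ is simple. So
(\ref{eqorder}) reads
\begin{equation}\label{eqfinal}
1\ \ge\ (q-2)m+|w(\alpha)|,
\end{equation}
where $m$ and $|w(\alpha)|$ are positive integers. Therefore $q=2$, and the
Main Theorem is proved. \qed

\section{Applications}

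We begin with the case of equality.

\begin{proof}[Proof of Proposition~\ref{prptwo}]
When $q=2$ we have $i=j=1$ in (\ref{eqbasis}), so the slopes
$(\alpha\pm\mu)/2$ are $\beta$ and $\gamma$. Suppose that $M(\beta)$ is
hyperbolic. A lift of its holonomy is a point $x$ of $\cX(M)$ with
$s_\beta=0$ and $s_\gamma\neq0$. By Weil's infinitesimal rigidity,
$J_{M(\beta)}\ne0$ at $x$. Lemma~\ref{lemfill} shows that $\cX(M)$ is a
smooth curve near $x$, with local coordinate $s_\beta$. Thus $x$ lies on a
curve of characters on which $h$ has a pole at $x$. By
Proposition~\ref{prpreal}, $x$ is real, which is impossible. The same
argument applies to $\gamma$.

At the point given by Lemma~\ref{lemopp}, (\ref{eqfinal}) shows that
$|w(\alpha)|=1$. So $w$ is surjective, and its kernel is a boundary slope
$\sigma$ with $\Delta(\sigma,\delta)=|w(\delta)|$ for every slope $\delta$.
Hence $\Delta(\sigma,\alpha)=1$ and $\Delta(\sigma,\mu)=2m+1\ge3$.
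\end{proof}

The $(-2,3,7)$ pretzel knot illustrates the proposition (see \cite{Ma}).
Take the cyclic slope $\mu=19$ and the Seifert slope $\alpha=17$. The two
adjacent slopes $18$ and $1/0$ are exceptional, and $\sigma$ is the boundary
slope $16$.

Distance two also occurs with infinite fundamental group. Fill two cusps of
the three-component chain link exterior along $-3+1/n$ and $-1+1/m$, where
$m$ and $n$ are large positive integers. By
\cite[Theorems 1.2 and 1.3]{MP}, the result is hyperbolic, its filling along
$-1$ is a lens space, and its filling along $-3$ is small Seifert with base
$S^2(2,2m+1,2n-1)$. So Theorem~\ref{thmM} is sharp.

In the language of knots, our results read as follows.

\begin{cor}
A surgery on a hyperbolic knot in a lens space which yields a small Seifert
manifold is integral or half-integral. If its slope is $(2n+1)/2$ with
respect to some longitude, then the surgeries $n$ and $n+1$ are both
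exceptional, and the knot has a boundary slope in $(n,n+1)$ with denominator
at least three.
\end{cor}

\begin{proof}
Apply Theorem~\ref{thmM} and Proposition~\ref{prptwo}, taking $\mu$ to be
the meridian. Every slope at distance one from $(2n+1)/2$ lies in $[n,n+1]$.
\end{proof}

Two questions are left open. Our argument uses Lemma~\ref{lembdy}, so it
does not cover a filling with three cone points and infinite first homology;
this concerns only the rational longitude of $M$. Also, for knots in $S^3$
half-integral Seifert surgeries are conjectured not to exist (see \cite{D}).
The corollary restricts them but does not exclude them.

\end{document}
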